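\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\wt}{\widetilde}

\title{Virtual fibring of hyperbolic groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From a finite simplicial complex $C$ we construct a cubulated hyperbolic group that virtually algebraically fibres with kernel of type $F_n$ if and only if $C$ is $(n-1)$-connected. The analogous statements hold for $FP_n$ and $F$. As a consequence, no algorithm decides whether a cubulated hyperbolic group virtually fibres with finitely presented kernel, or with kernel of type $F$. This remains true in bounded cohomological dimension, and even when a fibration with kernel of type $FP$ is part of the input.
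\end{abstract}

\maketitle

\section{Introduction}

A group \emph{fibres} with kernel of a given finiteness type if it has an epimorphism onto $\Z$ whose kernel is of that type. It \emph{virtually fibres} if some subgroup of finite index fibres. Agol proved that closed hyperbolic $3$-manifolds virtually fibre over the circle \cite{Agol}. In higher dimensions, fibred cusped hyperbolic manifolds have been constructed in dimensions five and seven \cite{IMM,Guo}, and one would like a general criterion for virtual fibring.

For homological finiteness properties over a field there is one. Kielak \cite{K20} and Fisher \cite{Fisher} showed that an infinite virtually RFRS group of type $F$ virtually fibres with kernel of type $FP_n(\K)$ exactly when its $\ell^2$-Betti numbers over the field $\K$ vanish up to degree $n$. This applies to torsion-free cubulated hyperbolic groups. The dependence on $\K$ is real, and it obstructs the virtual fibring of some aspherical manifolds with hyperbolic fundamental group \cite{AOS,LMZ}.

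A fibration of a compact manifold also has finitely presented kernel, and no comparable criterion is known for this property; see \cite{KielakICM}. Italiano, Migliorini and Ng \cite{IMN} single out this gap. They construct hyperbolic groups of every cohomological dimension $d\ge3$ that fibre with finitely presented kernel.

We show that the gap cannot be closed by any computable criterion. We do so by determining the virtual fibring properties of a large family of hyperbolic groups.

\begin{maintheorem}\label{A}
There is an algorithm that takes a non-empty finite simplicial complex $C$ and returns a compact connected non-positively curved cube complex $X$, with $G=\pi_1X$ hyperbolic, and an epimorphism $\varphi\colon G\to\Z$ with the following property. Let $n\geq1$, and let $R$ be $\Z$ or a field. For each row of the table
\[
\begin{array}{l|l}
\text{property of } C & \text{type}\\ \hline
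(n-1)\text{-connected} & F_n\\
(n-1)\text{-acyclic over } R & FP_n(R)\\
\text{contractible} & F
\end{array}
\]
the following are equivalent:
\begin{enumerate}
\item $C$ has the property on the left;
\item $\ker\varphi$ has the type on the right;
\item $G$ virtually fibres with kernel of the type on the right.
\end{enumerate}
Moreover, $\dim X=3(2^{\dim C+1}-1)$.
\end{maintheorem}

The equivalence of (1) and (2) is modelled on the theorem of Bestvina and Brady for right-angled Artin groups \cite{BB}. The main point for us is the equivalence with (3), which concerns all characters of all finite-index subgroups at once. Choosing the complexes $C$ suitably gives the following.

\begin{maintheorem}\label{B}
There is a recursive sequence of finite presentations of cubulated hyperbolic groups $G_i$ of cohomological dimension at most $45$, and of epimorphisms $\varphi_i\colon G_i\to\Z$ with kernel of type $FP$, such that for each $i$ exactly one of the following holds:
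\begin{enumerate}
\item $\ker\varphi_i$ is of type $F$;
\item no group quasi-isometric to $G_i$ fibres with finitely presented kernel.
\end{enumerate}
The set of $i$ for which (1) holds is not recursive. In particular, virtual fibring with kernel of type $F$, or of type $F_n$ for a fixed $n\ge2$, is undecidable among cubulated hyperbolic groups.
\end{maintheorem}

Every $G_i$ is virtually compact special, hence virtually RFRS, and its $\ell^2$-Betti numbers vanish over every field. So the homological part of the fibring problem has a positive answer throughout the sequence, even over $\Z$, while the remaining part is undecidable. The Rips construction already shows that finite presentability of a given finitely generated subgroup of a hyperbolic group is undecidable \cite{BMS}, but it does not control the virtual fibrations of the ambient group.

Our construction is by branched covers, which were first used to find exotic subgroups of hyperbolic groups by Brady \cite{Brady}. Further exotic subgroups appear in \cite{Kropholler,IMM,LP}. We imitate the Salvetti complex one generator at a time, replacing each product with a circle by an irregular branched cover. A random labelled graph governs the sheets of this cover and makes the gluing acylindrical.

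The groups $G_i$ are not presented as fundamental groups of closed aspherical manifolds, and our results do not settle the virtual fibring question for manifolds of constant curvature.

\subsection*{Structure of the paper}
\begin{itemize}
\item Section~\ref{s:pre} collects the results that we quote.
\item Section~\ref{s:net} constructs the labelled graphs and the hyperplanes along which we branch.
\item Section~\ref{s:branch} describes the branching procedure.
\item Section~\ref{s:obs} computes the links and establishes two obstructions to virtual fibring.
\item Section~\ref{s:main} contains the proofs of Theorems~\ref{A} and~\ref{B}.
\item Section~\ref{s:next} raises some questions.
\end{itemize}

\section{Preliminaries}\label{s:pre}

We identify a simplex with its vertex set and allow the empty simplex, whose link is the whole complex. For a simplex $\rho$ of $L$, we write $L\setminus\rho$ for the full subcomplex on the vertices outside $\rho$. A complex is \emph{$k$-acyclic} if its reduced homology vanishes in all degrees from $-1$ to $k$.

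\subsection{Directed cube complexes}
A cube complex $X$ is \emph{directed} if its edges are oriented so that opposite sides of each square point the same way. Each cube is then identified with $[0,1]^k$, and the sum of the coordinates defines a map $X\to\R/\Z$. It lifts to a Morse function $f\colon\wt X\to\R$.

A vertex of $\lk(x)$ has \emph{sign} $+$ if the corresponding edge points away from $x$, and sign $-$ otherwise. The \emph{ascending} and \emph{descending links} are the full subcomplexes on the positive and on the negative vertices.

Suppose that $X$ is compact and connected and that all ascending links are non-empty. Then there is a directed cycle, so the induced map $\pi_1X\to\Z$ is non-zero. We rescale it to an epimorphism $\varphi$.

\begin{theorem}[{\cite[Corollary 2.6 and Theorem 4.1]{BB}}]\label{t:BB}
Suppose in addition that $X$ is non-positively curved. If all ascending and descending links are $(n-1)$-connected, $(n-1)$-acyclic over $R$, acyclic over $\Z$, or contractible, then $\ker\varphi$ is of type $F_n$, $FP_n(R)$, $FP$, or $F$ respectively.
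\end{theorem}

\subsection{Hyperbolic groups}
Let $X$ be a compact connected non-positively curved cube complex with hyperbolic fundamental group. The fundamental group of a connected locally convex subcomplex is a quasiconvex subgroup of $\pi_1X$. Hyperplane stabilisers are separable in $\pi_1X$ \cite{Agol,HW}.

\begin{theorem}[\cite{BF,Kap}]\label{t:BF}
Consider a finite graph of hyperbolic groups whose edge groups are quasiconvex in the adjacent vertex groups. Suppose that there is a bound on the length of the segments of the Bass--Serre tree that are fixed by a non-trivial element. Then the fundamental group is hyperbolic.
\end{theorem}

\subsection{Fibring and topology at infinity}

\begin{lemma}\label{l:jackson}
Let $H$ be a group with $H^1(H;\Z H)=H^2(H;\Z H)=0$. If $H$ fibres with finitely presented kernel $K$, then $H$ is simply connected at infinity.
\end{lemma}

\begin{proof}
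For $q=0,1$, the $H/K$-module $H^q(K;\Z H)$ is induced from the abelian group $H^q(K;\Z K)$. The Lyndon--Hochschild--Serre spectral sequence therefore gives
\[
H^q(K;\Z K)\cong H^1\bigl(\Z;H^q(K;\Z H)\bigr)\hookrightarrow H^{q+1}(H;\Z H)=0.
\]
So $K$ is infinite and one-ended. By a theorem of Jackson \cite{Jackson}, an extension of infinite finitely presented groups with one-ended kernel is simply connected at infinity.
\end{proof}

\section{Networks and hyperplanes}\label{s:net}

Fix a non-empty finite set $\cL$ of \emph{labels}. A \emph{network} is a finite directed graph in which every vertex carries a label, two incoming half-edges $\inn_0,\inn_1$, and two outgoing half-edges $\out_0,\out_1$. A walk may traverse edges in either direction. At each intermediate vertex it makes a \emph{turn}, which is the pair of half-edges by which it arrives and leaves.

\begin{definition}
A \emph{pattern} is a map $\alpha\colon\cL\to\{+,-,0,\times\}$. A turn at a vertex labelled $h$ is \emph{$\alpha$-legal} in the following cases, and no others:
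\begin{itemize}
\item $\alpha(h)=+$ and the turn is $\{\inn_i,\out_i\}$ for some $i$;
\item $\alpha(h)=-$ and the turn is $\{\inn_i,\out_{1-i}\}$ for some $i$;
\item $\alpha(h)=0$ and the two half-edges are distinct.
\end{itemize}
The pattern is \emph{subcritical} if $|\alpha^{-1}(\times)|>2|\alpha^{-1}(0)|$. A walk is \emph{legal} if there is a subcritical pattern $\alpha$ for which all its turns are $\alpha$-legal.
\end{definition}

\begin{lemma}\label{l:net}
There is a network with an edge $\delta_0$ such that legal walks have bounded length and no legal walk traverses $\delta_0$ twice.
\end{lemma}

\begin{proof}
Let $\cP$ be the finite set of subcritical patterns. Consider a half-edge at a vertex whose label is uniformly random. For $\alpha\in\cP$, the expected number of $\alpha$-legal turns containing this half-edge is
\[
1-\frac{|\alpha^{-1}(\times)|-2|\alpha^{-1}(0)|}{|\cL|}\le\lambda:=1-\frac1{|\cL|}.
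\]
Choose $r\ge1$ with $2|\cP|\lambda^r<1/6$ and put $b=3^{r+1}$. Then choose $s>r$ with $2|\cP|\lambda^s<1/(24b)$.

Take a Cayley graph of girth greater than $s$ of a finite quotient of the free group on two generators. The generators provide the directions and the indices $0,1$. Let $m$ be the number of edges, and label the vertices independently and uniformly.

Call an edge \emph{$j$-long} if it is the first edge of a legal walk with $j$ turns. For $j\le s$ these turns occur at distinct vertices, so an edge is $j$-long with probability at most $2|\cP|\lambda^j$. By Markov's inequality, there is a labelling in which fewer than $m/2$ edges are $r$-long and the number $k$ of $s$-long edges is less than $m/(8b)$. Call the $s$-long edges $\varepsilon_1,\dots,\varepsilon_k$.

Say that two edges are \emph{close} if a walk with at most $r$ turns contains both. Each edge is close to at most $b$ edges, and $m/2+2kb<m$. So we can successively choose edges $\delta_0,\dots,\delta_k$ that are not $r$-long, not close to one another, and not close to any $\varepsilon_j$. For $1\le i\le k$, exchange the terminal half-edges of $\varepsilon_i$ and $\delta_i$. This gives a network with $2k$ new edges, each containing a half-edge of some $\delta_i$.

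Suppose that a legal walk in the new network arrives at a vertex by a half-edge of $\delta_i$, where $0\le i\le k$. By the girth bound and the choice of the $\delta_j$, its next $r$ turns can lead only to unchanged edges other than $\delta_i$. So this part of the walk is a legal walk of the old network starting with $\delta_i$, and it stops after fewer than $r$ turns.

It follows that a legal walk never returns to $\delta_0$. Reading walks in both directions, it also follows that a new edge can occur only among the first $r$ or the last $r$ edges of a legal walk. The remaining middle part is a legal walk of the old network that avoids the $s$-long edges, so it makes fewer than $s$ turns.
\end{proof}

The labels will be families of disjoint hyperplanes in a cube complex, and the patterns will come from elements of its fundamental group.

\begin{lemma}\label{l:walls}
Let $X$ be a compact connected directed non-positively curved cube complex, not a point, with hyperbolic fundamental group. After replacing $X$ by a finite cover, there is a non-empty finite family $(Z_h)_{h\in\cL}$ with the following properties. Each $Z_h$ is a union of disjoint embedded hyperplanes, and we write $T_h$ for the tree dual to its preimage in $\wt X$.
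\begin{enumerate}
\item Each $Z_h$ cuts $X$ into closed parts $X_h^+$ and $X_h^-$, and every hyperplane of $Z_h$ has $X_h^+$ on one side and $X_h^-$ on the other.
\item No non-trivial $g\in\pi_1X$ fixes two edges of the same $T_h$.
\item For every non-trivial $g\in\pi_1X$, the following pattern $\alpha_g$ is subcritical. Put $\alpha_g(h)=\times$ if $g$ is loxodromic on $T_h$, and $\alpha_g(h)=0$ if $g$ fixes an edge of $T_h$. Otherwise let $\alpha_g(h)$ be the sign of the unique vertex fixed by $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
By hyperbolicity, there is a bound $a$ on the width of flat strips in $\wt X$. Let $w$ bound the number of hyperplanes meeting a closed ball of radius $a$. Choose $\ell\ge a$ so that the endpoints of every geodesic segment of length $\ell$ are strictly separated by more than $2w$ hyperplanes.

By separability of hyperplane stabilisers, there is a finite cover $X_1$ in which distinct hyperplanes of $\wt X$ at distance at most $\ell$ have distinct images. Let $\cL$ be the set of hyperplanes of $X_1$. They are embedded, and they are two-sided because $X_1$ is directed. Replace $X$ by the cover given by the kernel of $\pi_1X_1\to H_1(X_1;\Z/2)$, and let $Z_h$ be the preimage of $h$. Every loop crosses $Z_h$ an even number of times, which gives (1).

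Let $g\ne1$. Each hyperplane stabilised by $g$ contains an axis of $g$, and any two axes bound a flat strip. So two such hyperplanes are at distance at most $a$, which gives (2). Also, all such hyperplanes meet the ball of radius $a$ about a given point of an axis. Hence $|\alpha_g^{-1}(0)|\le w$.

A segment of length $\ell$ of the axis crosses more than $2w$ hyperplanes, and these have distinct labels. If $H$ is one of them, with label $h$, then the axis crosses each $g^jH$ exactly once. So $g$ is loxodromic on $T_h$. Hence $|\alpha_g^{-1}(\times)|>2w$.
\end{proof}

\section{The branching procedure}\label{s:branch}

Let $D$ be a non-empty finite flag complex. We call its vertices \emph{colours}. We use three kinds of complexes whose vertices have a colour and a sign.
\begin{itemize}
\item For a colour $v$, let $S_v$ be the $0$-sphere $\{(v,+),(v,-)\}$.
\item For distinct colours $u,v$, let $P_{uv}$ be the $8$-cycle that double covers the $4$-cycle $S_u*S_v$.
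\item For a subcomplex $K\subset D$, let $O(K)$ be the union of the joins $\ast_{v\in\sigma}S_v$ over the simplices $\sigma$ of $K$.
\end{itemize}
Thus $O(D)$ is the vertex link of the Salvetti complex of $D$.

\begin{definition}
A \emph{model link of type $\sigma\in D$} is obtained by partitioning $\sigma$ into pairs and singletons. It is the join of one $P_{uv}$ for each pair $\{u,v\}$, one $S_v$ for each singleton $\{v\}$, and $O(\lk_D\sigma)$.

A \emph{$D$-complex} is a compact connected directed cube complex with a colour on each edge and a type $\sigma(x)\in D$ on each vertex, such that:
\begin{enumerate}
\item[(a)] opposite sides of a square have the same colour;
\item[(b)] $\lk(x)$, with its colours and signs, is a model link of type $\sigma(x)$;
\item[(c)] the types at the ends of an edge of colour $v$ differ at most by $v$;
\item[(d)] some vertex has empty type.
\end{enumerate}
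\end{definition}

Model links are flag, so a $D$-complex is non-positively curved. Its dimension is $\dim D+1$. The aim of this section is the following.

\begin{theorem}\label{t:branch}
For every non-empty finite flag complex $D$ there is a $D$-complex with hyperbolic fundamental group.
\end{theorem}

Connected finite covers of $D$-complexes are clearly $D$-complexes. We also need to subdivide.

\begin{lemma}\label{l:sub}
The cubical subdivision of a $D$-complex is a $D$-complex.
\end{lemma}

\begin{proof}
Let $Q$ be a cube with set of colours $\tau$, and let $x$ be a vertex of $Q$. Give the centre of $Q$ the type $\sigma(x)\cup\tau$. By (c) this does not depend on $x$, and (c) continues to hold.

The link of the centre is the join of the $S_v$, for $v\in\tau$, with the link in $\lk(x)$ of the simplex corresponding to $Q$. We compute the latter factor by factor. In $P_{uv}$, a vertex of colour $u$ has link $S_v$ and an edge has empty link. In $S_v$, a vertex has empty link. In $O(K)$, a simplex over $\rho\in K$ has link $O(\lk_K\rho)$. The result is a model link of type $\sigma(x)\cup\tau$.
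\end{proof}

We prove Theorem~\ref{t:branch} by induction on the number of colours. For one colour, take a circle with a single vertex of empty type. Otherwise fix a colour $v$, let $U$ be its set of neighbours, and let $X$ be a $(D\setminus v)$-complex with hyperbolic fundamental group.

Apply Lemma~\ref{l:walls} to $X$ and then subdivide, so that $Z_h$ and $X_h^\pm$ become subcomplexes. At each vertex of $Z_h$, the link has a singleton factor $S_u$ whose points lead to the two sides.

Let $A\subset X$ be the union of the cubes whose colours lie in $U$ and whose vertices have types contained in $U$. By (c), the link of a vertex in $A$ is the full subcomplex of its link in $X$ on the colours in $U$. So $A$ is locally convex, though possibly disconnected. If $x\in A$ has type $\sigma$, then
\begin{equation}\label{e:links}
\lk_X(x)=\Sigma*O(\lk_{D\setminus v}\sigma),\qquad \lk_A(x)=\Sigma*O\bigl(\lk_D(\sigma\cup v)\bigr),
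\end{equation}
where $\Sigma$ is the join of the pair and singleton factors.

Take the network of Lemma~\ref{l:net} for the labels $\cL$, and glue as follows.
\begin{enumerate}
\item For each vertex of the network, with label $h$, form a \emph{junction}. It consists of two copies $A_0^+,A_1^+$ of $A\cap X_h^+$ and two copies $A_0^-,A_1^-$ of $A\cap X_h^-$, all glued along $A\cap Z_h$. Each union $A_i^+\cup A_j^-$ is a copy of $A$.
\item For each edge of the network, take a copy of $A\times[0,2]$, where $[0,2]$ consists of two edges of colour $v$ pointing upwards.
\item If the edge ends in $\inn_i$, glue $A\times\{2\}$ to $A_i^+\cup A_i^-$ in the junction at its terminal vertex. If it starts in $\out_i$, glue $A\times\{0\}$ to $A_i^+\cup A_{1-i}^-$ in the junction at its initial vertex.
\item On the edge $\delta_0$ only, glue $A\times\{1\}$ to $A\subset X$.
\end{enumerate}
Let $Y$ be the component containing $X$, and let $p\colon Y\to X$ be the natural projection. Vertices of $X$ keep their types. Every other vertex $y$ is given the type $\sigma(p(y))\cup v$.

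\begin{lemma}\label{l:Y}
$Y$ is a $D$-complex.
\end{lemma}

\begin{proof}
Only (b) needs checking. Let $y$ be a vertex, $x=p(y)$ and $\sigma=\sigma(x)$.

If $y\in X\setminus A$, the link is unchanged and $v\notin\lk_D\sigma$. If $y\in A\subset X$, the link is $\lk_X(x)\cup(S_v*\lk_A(x))$, which equals $\Sigma*O(\lk_D\sigma)$ by \eqref{e:links}.

Suppose that $y$ lies on $A\cap Z_h$ in a junction labelled $h$. Write $\lk_A(x)=S_u*\Lambda$, with $S_u$ normal to $Z_h$. Then $\lk(y)$ is the join of $\Lambda$ with the cycle of directions
\[
\inn_0,\ A_0^+,\ \out_0,\ A_1^-,\ \inn_1,\ A_1^+,\ \out_1,\ A_0^-,
\]
and this cycle is $P_{uv}$. At all remaining vertices the link is $S_v*\lk_A(x)$. In both cases \eqref{e:links} shows that we obtain a model link of type $\sigma\cup v$.
\end{proof}

Let $J$ be a component of a junction labelled $h$. We name three kinds of subcomplexes of its universal cover $\wt J$:
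\begin{itemize}
\item a \emph{wall} is a component of the preimage of $A\cap Z_h$;
\item a \emph{piece} is a component of the preimage of some $A_i^\pm$;
\item a \emph{sheet} is a component of the preimage of some $A_i^+\cup A_j^-$.
\end{itemize}
Each sheet corresponds to one of the four half-edges. Walls, pieces and sheets are convex, and a lift $\wt p$ of $p$ embeds each of them as a convex subcomplex of $\wt X$. In particular, $p_*$ is injective on their stabilisers. The incidence graph of pieces and walls is the Bass--Serre tree of a splitting of $\pi_1J$.

\begin{lemma}\label{l:junction}
The group $\pi_1J$ is hyperbolic. If a non-trivial $g\in\pi_1J$ stabilises two distinct sheets, then the corresponding half-edges form an $\alpha_{p_*g}$-legal turn.
\end{lemma}

\begin{proof}
By convexity, distinct walls of a piece map into distinct components of the preimage of $Z_h$. So by Lemma~\ref{l:walls}(2), no non-trivial element stabilises two walls of a piece. Since fixed sets in trees are connected, no non-trivial element stabilises any two walls. Theorem~\ref{t:BF} now shows that $\pi_1J$ is hyperbolic.

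Each sheet determines a subtree, which contains all the walls of its pieces. If the two sheets were disjoint, then $g$ would fix the bridge between their subtrees. The endpoints of the bridge are distinct walls, which is impossible.

So the sheets intersect, and hence they correspond to distinct half-edges. Their intersection is connected and $g$-invariant. By the gluing rule, it is a positive piece if the turn is $\{\inn_i,\out_i\}$, a negative piece if the turn is $\{\inn_i,\out_{1-i}\}$, and a wall otherwise.

In the last case $p_*g$ fixes an edge of $T_h$, so $\alpha_{p_*g}(h)=0$. In the first two cases $p_*g$ fixes a vertex of $T_h$ with the sign of the piece, so $\alpha_{p_*g}(h)$ is that sign or $0$. The turn is legal in every case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:branch}]
By Lemma~\ref{l:Y}, it remains to show that $\pi_1Y$ is hyperbolic. Split $Y$ along its hyperplanes of colour $v$. The vertex spaces are $X$, components of junctions, and components of $A\times\{1\}$ on edges other than $\delta_0$. All have hyperbolic fundamental group. The edge spaces are components of $A$, and they are locally convex in the vertex spaces.

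Suppose that $g\ne1$ fixes a segment of positive length in the Bass--Serre tree. Then $p_*g\ne1$, so $\alpha_{p_*g}$ is subcritical. Cut the segment at the vertices corresponding to lifts of $X$.

Each part follows a walk in the network. It passes straight through the middle of every edge other than $\delta_0$, because the corresponding vertices of the tree have valence two. Its turns are $\alpha_{p_*g}$-legal by Lemma~\ref{l:junction}. A part lying between two cuts would give a legal walk that traverses $\delta_0$ twice.

By Lemma~\ref{l:net}, there are therefore at most two parts, and both have bounded length. We conclude by Theorem~\ref{t:BF}.
\end{proof}

\section{Thickening and obstructions to virtual fibring}\label{s:obs}

\subsection{The thickening}
The branching creates critical vertices whose types have even size. We make these harmless by a thickening, in the spirit of Osajda's thickening \cite{Osajda} and the enlargement of \cite{IMN}.

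Let $C$ be a non-empty finite flag complex. Let $D$ have three vertices $(\tau,1),(\tau,2),(\tau,3)$ for each non-empty simplex $\tau$ of $C$. A set of vertices spans a simplex of $D$ when the union of the corresponding $\tau$ is a simplex of $C$. We call this union its \emph{support}. Since $C$ is flag, so is $D$.

\begin{lemma}\label{l:thick}
The complex $D$ is homotopy equivalent to $C$. If $\sigma\in D$ is non-empty and $|\sigma|$ is even or equal to $1$, then $\lk_D\sigma$ is a cone.
\end{lemma}

\begin{proof}
Let $\Delta_\tau$ be the simplex spanned by all vertices with support contained in $\tau$. These simplices cover $D$, and $\Delta_\tau\cap\Delta_{\tau'}=\Delta_{\tau\cap\tau'}$. The nerve lemma gives $D\simeq C$.

Let $\sigma$ be as in the statement, with support $\tau$. The number $|\Delta_\tau|=3(2^{|\tau|}-1)$ is odd and at least $3$, so $\sigma\ne\Delta_\tau$. Any vertex of $\Delta_\tau$ outside $\sigma$ is a cone point of $\lk_D\sigma$.
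\end{proof}

For the rest of this section, $X$ is a $D$-complex and $G=\pi_1X$.

\begin{lemma}\label{l:asc}
At a vertex of empty type, the ascending and descending links are isomorphic to $D$. At every other vertex they are contractible.
\end{lemma}

\begin{proof}
At a vertex of type $\sigma$, each of these links is a join. It has a factor consisting of two disjoint edges for each pair, a point for each singleton, and the factor $\lk_D\sigma$. If $\sigma\ne\varnothing$, then either there is a singleton or $|\sigma|$ is even. In both cases one factor is a cone.
\end{proof}

\subsection{The homological obstruction}
The next statement parallels the computation of homology growth for right-angled Artin groups in \cite{AOS21}.

\begin{proposition}\label{p:hom}
Let $\K$ be a field. If $G$ virtually fibres with kernel of type $FP_n(\K)$, then $C$ is $(n-1)$-acyclic over $\K$.
\end{proposition}

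\begin{proof}
Passing to a finite cover, we may assume that there is an epimorphism $\psi\colon G\to\Z$ with kernel of type $FP_n(\K)$. Define $\varphi_0\colon G\to\Z$ by $f(gx)=f(x)+\varphi_0(g)$. Let $\LL=\K(s)((t))$ and $\mathcal O=\K(s)[[t]]$, and let $g\in G$ act on $\LL$ by multiplication by $s^{\psi(g)}t^{\varphi_0(g)}$. We compute $H_j(G;\LL)$ in two ways.

By Shapiro's lemma,
\[
H_j\bigl(G;\K(t)[s^{\pm1}]\bigr)\cong H_j\bigl(\ker\psi;\K(t)\bigr).
\]
For $j\le n$ this is finite-dimensional over $\K(t)$, so it is a torsion $\K(t)[s^{\pm1}]$-module. Hence $H_j(G;\LL)=0$ for $j\le n$.

For the second computation, let $x\in\wt X$ be a vertex of empty type. The quotient of the cellular chain complex $C_*(\wt X)$ by the cubes not containing $x$ is the augmented chain complex $\wt C_{*-1}(\lk x)$. Compose the quotient map with the projection $\lk x=O(D)\to D$. Doing this for all such $x$ gives a $G$-equivariant chain map
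\[
\kappa\colon C_*(\wt X)\longrightarrow\bigoplus_{\sigma(x)=\varnothing}\wt C_{*-1}(D).
\]
Tensor both sides over $\Z G$ with $\LL$. On the left, let $E$ be the $\mathcal O$-span of the elements $t^{-\min f(Q)}\otimes Q$, where $Q$ is a cube. On the right, let $E'$ be the $\mathcal O$-span of the elements $t^{-f(x)}\otimes c$, where $c$ lies in the summand of $x$. These are finitely generated free $\mathcal O$-complexes, and $\kappa(E)\subset E'$.

Modulo $t$, the boundary of a cube retains only the faces containing its lowest vertex. So $E/tE$ is the direct sum, over the vertices of $X$, of the shifted augmented chain complexes of the ascending links. Likewise, modulo $t$ the image of a cube under $\kappa$ retains only the component at its lowest vertex. So $E/tE\to E'/tE'$ is the projection onto the summands of empty type.

The other summands are acyclic by Lemma~\ref{l:asc}. The mapping cone of $E\to E'$ is therefore acyclic modulo $t$, and hence acyclic by Nakayama's lemma. Inverting $t$, we obtain
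\[
H_j(G;\LL)\cong\wt H_{j-1}(D;\LL)^{N},
\]
where $N\ge1$ is the number of vertices of $X$ of empty type. Comparing the two computations proves the proposition.
\end{proof}

\subsection{The homotopical obstruction}
We read off the topology at infinity from punctured links, following Brady and Meier \cite{BM}.

\begin{lemma}\label{l:punct}
Suppose that $C$ is $1$-acyclic over $\Z$. Then so is $L\setminus\rho$, for every model link $L$ and every simplex $\rho$ of $L$.
\end{lemma}

\begin{proof}
Write $L=\Sigma*O(\lk_D\sigma)$, where $\Sigma$ is a sphere of dimension $|\sigma|-1$. If $\rho$ meets $\Sigma$, then some join factor of $L\setminus\rho$ is an arc or a point, and we are done. Otherwise $L\setminus\rho=\Sigma*O'$, where $O'=O(\lk_D\sigma)\setminus\rho$.

We use the standard splitting for inflated complexes; compare \cite{BWW}. For each vertex $u$ of $\lk_D\sigma$, choose a lift $u'$ in $O'$. Let $W$ be the set of those $u$ that have a second lift $u''$ in $O'$. Regard augmented chains as elements of the exterior algebra on the vertices, and change basis to the elements $u'$ and $u''-u'$. The latter are cycles, so the chain complex splits according to which of them occur. This gives
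\[
\wt H_j(L\setminus\rho)\cong\bigoplus_{\tau\in\lk_D\sigma,\ \tau\subset W}\wt H_{j-|\sigma\cup\tau|}\bigl(\lk_D(\sigma\cup\tau)\bigr).
\]
Let $j\le1$. A summand with $|\sigma\cup\tau|\ge3$ vanishes for degree reasons. A summand with $|\sigma\cup\tau|\in\{1,2\}$ vanishes by Lemma~\ref{l:thick}. The only other possible summand is $\wt H_j(D)=0$.
\end{proof}

\begin{proposition}\label{p:htpy}
Suppose that $C$ is $1$-acyclic over $\Z$ but not simply connected. Then no group quasi-isometric to $G$ fibres with finitely presented kernel.
\end{proposition}

\begin{proof}
Fix a vertex $x_0\in\wt X$ of empty type. Let $X_r$ be the union of the cubes of $\wt X$ all of whose vertices are at combinatorial distance at least $r$ from $x_0$.

Each cube has a unique vertex nearest to $x_0$. At a vertex $x$, the edges leading towards $x_0$ span a simplex $\rho_x$ of $\lk x$, and the cubes with nearest vertex $x$ correspond to the simplices of $\lk x\setminus\rho_x$. Thus $X_r$ is obtained from $X_{r+1}$ by coning off a copy of $\lk x\setminus\rho_x$ for each $x$ at distance $r$. These complexes are $1$-acyclic by Lemma~\ref{l:punct}. We draw two conclusions.

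First, $H^j(X_r,X_{r+1})=0$ for $j\le2$. Hence, in these degrees,
\[
H^j(G;\Z G)=H^j_c(\wt X)=\varinjlim H^j(\wt X,X_r)=0.
\]

Second, every $X_r$ is connected and $\pi_1X_{r+1}\to\pi_1X_r$ is surjective. Now $X_1$ is a deformation retract of $\wt X\setminus\{x_0\}$. By geodesic retraction, the latter is homotopy equivalent to $\lk x_0=O(D)$. This complex retracts onto $D$, so it is not simply connected. Therefore every $X_r$ with $r\geq1$ contains a loop that is essential in $\wt X\setminus\{x_0\}$, and $G$ is not simply connected at infinity.

Both conclusions are quasi-isometry invariants of finitely presented groups \cite[Section 18.2]{Geo}. We conclude by Lemma~\ref{l:jackson}.
\end{proof}

\section{Proofs of the main results}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{A}]
Subdivide $C$ barycentrically to make it flag, and form its thickening $D$. Whether a finite cube complex with directions, colours and types is a $D$-complex is decidable. There is also a procedure that halts on a finite presentation exactly when the group is hyperbolic \cite{Pap}.

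Enumerate all $D$-complexes and run this procedure on their fundamental groups in parallel. By Theorem~\ref{t:branch}, it halts on some $X$. Return $X$ and the epimorphism $\varphi$ defined by its directions. The dimension of $X$ is $\dim D+1=3(2^{\dim C+1}-1)$.

The implication (1)$\Rightarrow$(2) follows from Lemmas~\ref{l:thick} and~\ref{l:asc} and Theorem~\ref{t:BB}. The implication (2)$\Rightarrow$(3) is trivial. We prove (3)$\Rightarrow$(1) row by row.

For $FP_n$ over a field, this is Proposition~\ref{p:hom}. A group of type $FP_n(\Z)$ is of type $FP_n$ over every field, and a finite complex that is $(n-1)$-acyclic over every field is $(n-1)$-acyclic over $\Z$. This settles $FP_n(\Z)$, and also $F_1$.

Suppose that $G$ virtually fibres with kernel of type $F_n$, where $n\ge2$. Then $C$ is $(n-1)$-acyclic over $\Z$. A finite-index subgroup is quasi-isometric to $G$, so $C$ is simply connected by Proposition~\ref{p:htpy}. By the Hurewicz theorem, $C$ is $(n-1)$-connected.

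Finally, a kernel of type $F$ is of type $F_n$ for all $n$, so in that case $C$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By a theorem of S.~P.~Novikov \cite[Section 10]{VKF}, there is a recursive sequence of finite presentations of groups $\Pi_i$ with $H_1(\Pi_i;\Z)=H_2(\Pi_i;\Z)=0$ such that $\{i:\Pi_i=1\}$ is not recursive.

The second homology of the presentation complex of $\Pi_i$ is free abelian. It is generated by spherical classes, because $H_2(\Pi_i;\Z)=0$. So an exhaustive search finds simplicial maps from triangulated $2$-spheres that represent a basis. Attaching $3$-cells along these maps and triangulating, we obtain a recursive sequence of finite acyclic complexes $C_i$ of dimension at most $3$, with $\pi_1C_i=\Pi_i$.

Apply the algorithm of Theorem~\ref{A} to $C_i$, obtaining $G_i$ and $\varphi_i$. The cube complexes have dimension at most $45$. By Lemma~\ref{l:asc} and Theorem~\ref{t:BB}, every $\ker\varphi_i$ is of type $FP$.

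If $\Pi_i=1$, then $C_i$ is contractible and $\ker\varphi_i$ is of type $F$. If $\Pi_i\ne1$, then Proposition~\ref{p:htpy} gives alternative (2). So (1) holds exactly when $\Pi_i=1$.
\end{proof}

\section{Further directions}\label{s:next}

The bound $45$ comes from the thickening, which we have not tried to optimise. It would be interesting to know the least cohomological dimension in which virtual fibring is undecidable, and whether the groups can be taken to be hyperbolic right-angled Coxeter groups, as in \cite{IMN}.

A harder question is whether Theorem~\ref{B} holds for closed aspherical manifolds with hyperbolic fundamental group. Our argument would require vertex links that are homology spheres with arbitrary superperfect fundamental group, and that still satisfy an analogue of Lemma~\ref{l:asc} after branching.

Finally, fundamental groups of closed hyperbolic manifolds of dimension at least three are simply connected at infinity, so the obstruction of Proposition~\ref{p:htpy} does not arise for them. Theorem~\ref{B} does show that a proof of their virtual fibring must use more than hyperbolicity, virtual specialness and the existence of a kernel of type $FP$.

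\end{document}
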